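\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\NL}{\mathcal N}
\newcommand{\VV}{\mathcal V^d}
\newcommand{\Fil}{\mathsf F}
\newcommand{\hyp}{\mathsf h}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\res}{res}

\begin{document}
\title{The sharp degree bound for Hodge loci of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\addtocounter{section}{-1}

\section{Introduction}

\subsection{Foreword}
By Noether's theorem, every curve on a very general surface of degree $d\geq4$ in $\PP^3$ is cut out by another surface. Containing a line imposes $d-3$ conditions on the surface, and containing a plane curve of degree $e$, with $2\leq e\leq d/2$, imposes $e(d-e)-3$. Green and Voisin showed that for $d\geq 5$ lines and conics give the two largest families of exceptions.

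In every dimension, one expects a cohomology class that stays in a step of the Hodge filtration along a large family of hypersurfaces to be carried by subvarieties of low degree. Otwinowska~\cite{O3} proved this when the expected degree of these subvarieties is at most a small power of $d$.

We determine {\em the asymptotically optimal relation between the codimension of the family and the degree of the subvarieties}. The bound holds in any smooth ambient variety, in a range of codimensions whose order of magnitude is also optimal. In $\PP^{2n+1}$ we obtain the exact answer for large $d$: {\em for every $e\leq d/2$, among the classes not carried by a subvariety of degree less than $e$, the largest Hodge loci are those of the complete intersections of type $(1,\dots,1,e)$}.

\subsection{Statement of the main theorem}
Let $Y\subset\PP^M$ be a smooth connected complex projective variety of dimension $N+1\geq3$, embedded by a very ample sheaf $\OO(1)$. Throughout the paper $n=\lfloor N/2\rfloor$. Put $S_t=H^0(Y,\OO(t))$, and let $\VV\subset S_d$ be the set of equations $F$ of smooth hypersurfaces $\iota\colon X_F\to Y$. Subvarieties are closed and reduced, but may be reducible. Cohomology has complex coefficients unless stated otherwise.

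\subsubsection{The degree of a class}
The vanishing cohomology $H^N(X_F)_\ev$ is the orthogonal complement of $\iota^*H^N(Y)$. Suppose $N=2n$. For an $n$-cycle $D$ on $X_F$, let $[D]_\ev$ be the projection of its class to $H^N(X_F)_\ev$. For a subvariety $W\subset X_F$ of pure dimension $n$, let $H(W)$ be the span of the $[D]_\ev$, where $D$ runs over the components of $W$. For $\lambda\in H^N(X_F)_\ev$ put
\[
\deg\lambda=\min\{\deg W : \lambda\in H(W)\},
\]
with $\deg\lambda=\infty$ if there is no such $W$.

\subsubsection{Hodge loci}
Let $\Fil^\bullet$ be the Hodge filtration, let $1\leq p\leq N$, and let $\lambda\in\Fil^pH^N(X_F)_\ev$. For $G$ near $F$, write $\lambda_G$ for the flat transport of $\lambda$. The Hodge locus $\NL^p_\lambda$ is the analytic germ at $F$ defined by $\lambda_G\in\Fil^pH^N(X_G)$. Its codimension is the least codimension in $\VV$ of one of its components.

\subsubsection{The function $\Phi$}\label{phi}
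Put $g(1)=1$, and for $0\leq x<1$ put
\[
g(x)=1-\nu(1-x)^{n+1}-\bigl(1-\nu(1-x)\bigr)^{n+1},
\qquad \nu=\Bigl\lfloor\frac1{1-x}\Bigr\rfloor .
\]
By convexity, $1-g(x)$ is the maximum of $\sum\mu_i^{n+1}$ over finite sequences with $0\leq\mu_i\leq1-x$ and $\sum\mu_i\leq1$. The function $g$ is continuous and nondecreasing, and $1-(1-x)^n\leq g(x)\leq1-(1-x)^{n+1}$. For $x\geq0$ define
\[
\Phi(x)=\inf\{g(x_1)+\dots+g(x_l) : l\geq 1,\ x_j\in[0,1],\ x_1+\dots+x_l=x\}.
\]
Then $\Phi$ is nondecreasing and subadditive, and $x\leq\Phi(x)\leq(n+1)x$. In particular it is continuous, and $\Phi(x)=x$ when $x$ is an integer. Since $g$ is concave on $[0,\frac12]$, we have
\[
\Phi(x)=g(x)=1-x^{n+1}-(1-x)^{n+1}\qquad(0\leq x\leq\tfrac12).
\]

\subsubsection{Statement}

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is a constant $C$, depending only on $Y$, $\OO(1)$ and $\varepsilon$, with the following property. Let $d\geq C$, $F\in\VV$ and $1\leq p\leq N$. Let $\lambda\in\Fil^pH^N(X_F)_\ev$ be a nonzero class with $\codim\NL^p_\lambda\leq d^{n+2}/C$. Then
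\begin{enumerate}
\item $N=2n$, and
\item $\deg\lambda$ is finite and satisfies
\[
\Phi\Bigl(\frac{\deg\lambda}{d}\Bigr)\frac{d^{n+1}}{(n+1)!}
\leq(1+\varepsilon)\codim\NL^p_\lambda .
\]
\end{enumerate}
\end{theorem}

\begin{cor}\label{linear}
For every $\varepsilon>0$ there is a constant $C$, depending only on $Y$, $\OO(1)$ and $\varepsilon$, with the following property. Let $b\geq1$ and $1\leq p\leq N$, and let $\lambda\in\Fil^pH^N(X_F)_\ev$ be nonzero with $\codim\NL^p_\lambda\leq b\,d^p/p!$.
\begin{enumerate}
\item If $d\geq Cb$, then $N=2p$ and $\deg\lambda\leq(1+\varepsilon)b$.
\item If $N=2p$ and $d\geq C\sqrt b$, then $\deg\lambda\leq(p+1+\varepsilon)b$.
\end{enumerate}
\end{cor}

The main theorem of~\cite{O3}, which completes~\cite{O2}, is assertion~1 under the hypotheses $p\leq N/2$ and $d\geq Cb^a$, where $a=2^{h^0(Y,\OO(1))-1}$. Both the linear bound and the case $p>N/2$ are conjectured there. Assertion~1 uses only the slope of $\Phi$ at the origin.

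\subsubsection{The case of projective space}
Put $\kappa_1=\binom{d+n}{n}-(n+1)^2$, and for $2\leq e\leq d/2$ put
\[
\kappa_e=\binom{d+n+1}{n+1}-\binom{d-e+n+1}{n+1}-\binom{e+n+1}{n+1}+1-n(n+2).
\]
For $n=1$ these numbers are $d-3$ and $e(d-e)-3$.

\begin{theorem}\label{exact}
Let $Y=\PP^{2n+1}$. There is a $d_0$, depending only on $n$, such that the following holds for $d\geq d_0$, $1\leq e\leq d/2$ and $1\leq p\leq n$. If $\lambda\in\Fil^pH^{2n}(X_F)_\ev$ and $e\leq\deg\lambda\leq\infty$, then
\[
\codim\NL^p_\lambda\geq\kappa_e .
\]
Equality holds if and only if $\lambda$ is a multiple of $[D]_\ev$ for an $n$-dimensional complete intersection $D\subset\PP^{2n+1}$ of type $(1,\dots,1,e)$ contained in $X_F$. For every such $D$ we have $\deg[D]_\ev=e$.
\end{theorem}

Neither the function $\Phi$ nor the exponent $n+2$ in Theorem~\ref{main} can be improved.

\begin{theorem}\label{optimal}
Let $Y=\PP^{N+1}$ and let $X_F$ be the Fermat hypersurface of degree $d\geq4$.
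\begin{enumerate}
\item Suppose $N=2n$ and fix $x>0$ and $\varepsilon>0$. For all large $d$ there is a rational class $\lambda\in H^N(X_F)_\ev$ with $xd\leq\deg\lambda<\infty$ and
\[
\codim\NL^n_\lambda\leq(\Phi(x)+\varepsilon)\frac{d^{n+1}}{(n+1)!}.
\]
\item For every $N\geq2$ there is a nonzero $\lambda\in\Fil^{n+1}H^N(X_F)_\ev$ with $\codim\NL^{n+1}_\lambda\leq\binom{d+n+2}{n+2}$.
\end{enumerate}
\end{theorem}

It follows that the orders $b$ and $\sqrt b$ and the factor $p+1$ in Corollary~\ref{linear} are optimal as well.

For algebraicity alone, a jet of low order suffices. We say that $\NL^p_\lambda$ {\em contains a smooth germ $(T,F)$ to order $r$} if its equations, restricted to $T$, lie in the $(r+1)$-st power of the maximal ideal.

\begin{theorem}\label{jets}
Let $Y=\PP^{2n+1}$ and $r\in\{2,3,4\}$. There is a constant $C$, depending only on $n$, such that the following holds for $d\geq C$. Let $\lambda\in H^{n,n}(X_F)_\ev$, and assume that $\lambda$ is rational if $r=4$. If $\NL^n_\lambda$ contains to order $r$ a smooth germ of codimension at most $d^{n+r-1}/C$, then $\deg\lambda<\infty$.
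\end{theorem}

The order $2$ cannot be lowered. In Section~\ref{fake} we give complex $(n,n)$-classes of infinite degree whose Hodge locus has a Zariski tangent space of codimension $\kappa_1$.

For rational classes, the first cases of Theorem~\ref{exact} were known. The case $n=1$, $e\leq2$ is due to Green and Voisin~\cite{Gre,V1,V2}, for all $d\geq5$. The case $e=1$ is due to Otwinowska~\cite{O1}. Villaflor Loyola~\cite{Vi} proved the bound $\kappa_2$ at the Fermat point. Second order invariants of Hodge loci were introduced by Maclean~\cite{Ma}, and used by Duque Franco and Villaflor Loyola~\cite{DV} to study classes that imitate a linear space to first order.

\subsection{Structure of the proof}

\subsubsection{Algebraic invariants}
We use the ideals that Otwinowska~\cite{O3}, following Green and Voisin, attaches to the periods of $\lambda$ (Section~\ref{invariants}). We also keep her plan of finding elements of low degree in these ideals and then applying monodromy.

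\subsubsection{Local study}
An inequality for products of linear systems produces the elements of low degree (Proposition~\ref{low}). It gives poor constants, but it needs no information on the scheme structure of their zero set. The sharp constants come from two dimension counts (Propositions~\ref{count} and~\ref{exactcount}). The function $g$ measures the cost of making $X_F\cap V$ reducible, for a variety $V$ of dimension $n+1$.

\subsubsection{Global study}
Proposition~\ref{support} shows that $\lambda$ is supported on this zero set. The main results follow in Section~\ref{global}. The first three propositions are proved in Sections~\ref{prooflow}--\ref{proofexact}, and Theorems~\ref{optimal} and~\ref{jets} in Sections~\ref{examples} and~\ref{proofjets}.

\subsubsection{Remark}
We do not compute $C$ or $d_0$. In particular we do not prove Theorem~\ref{exact} in small degrees, and we do not find the best constant in the threshold $d^{n+2}/C$.

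\section{Algebraic invariants of Hodge loci}\label{invariants}

From now on $d$ is large in terms of $Y$ and $\OO(1)$.

\subsection{Periods and their ideals}
Let $\widehat Y\subset\C^{M+1}\setminus\{0\}$ be the cone over $Y$. Let $\Omega^i_t$ be the space of holomorphic $i$-forms on $\widehat Y$ that are homogeneous of weight $t$, and write $\partial$ for the exterior derivative. We have $\Omega^i_t=H^0(Y,(\bigwedge^i\mathcal P)(t))$, where $\mathcal P$ is an extension of $\OO_Y$ by $\Omega^1_Y$. Thus $\Omega^0_t=S_t$, and $K_t:=\Omega_t^{N+2}$ equals $H^0(Y,K_Y(t))$. Put $S=\bigoplus S_t$ and $K=\bigoplus K_t$.

Represent the Poincar\'e dual of $\lambda\in H^N(X_F)_\ev$ by a cycle with complex coefficients. Take a tube over it in $Y\setminus X_F$, and let $\gamma$ be the preimage of this tube in the unit sphere of $\widehat Y$. For $G$ near $F$ and $\omega\in K_{jd}$, the integral $\int_\gamma\omega/G^j$ is a fixed nonzero multiple of $\lambda_G\smile\res[\omega/G^j]$. By Griffiths' theorem (\cite{Gri}, \cite[Chapter~6]{V3}), these residues span $\Fil^{N+1-j}H^N(X_G)_\ev$, which is the orthogonal of $\Fil^jH^N(X_G)_\ev$. Hence $\NL^p_\lambda$ has the equations
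\[
\int_\gamma\frac{\omega}{G^p}=0\qquad(\omega\in K_{pd}).
\]

For $j\geq1$ and $\omega\in K_{jd}$, put $\Lambda_j(\omega)=\int_\gamma\omega/F^j$. Taylor's formula and Stokes' formula give
\begin{align}
\int_\gamma\frac{\omega}{(F+\theta)^p}&=\sum_{i\geq0}\binom{-p}{i}\Lambda_{p+i}(\theta^i\omega)
&&(\theta\in S_d\text{ small}),\label{taylor}\\
j\,\Lambda_{j+1}(\partial F\wedge\eta)&=\Lambda_j(\partial\eta)
&&(\eta\in\Omega^{N+1}_{jd}).\label{stokes}
\end{align}
Let $E_j=E_j(\lambda)\subset S$ be the homogeneous ideal defined by
\[
(E_j)_t=\{P\in S_t : \Lambda_j(PK_{jd-t})=0\}.
\]
These are the ideals of~\cite{O3}, indexed here by the order of the pole. We have $E_{j+1}\subset E_j$, because $\Lambda_{j+1}(F\omega)=\Lambda_j(\omega)$. Moreover $E_p=S$ if and only if $\lambda\in\Fil^p$.

\subsection{Reminders on subvarieties}\label{reminders}
For a subvariety $Z\subset\PP^M$, let $h_Z(t)$ be the dimension of the space of restrictions to $Z$ of forms of degree $t$. Recall that a subvariety of pure dimension and of degree $e$ is cut out, as a set, by forms of degree $e$.

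\begin{lemma}\label{hilbert}
Let $Z\subset\PP^M$ have pure dimension $k$, with $1\leq k<M$, and degree $e$. For $t\geq1$,
\[
\sum_{i=0}^{\min(e-1,t)}\binom{t-i+k}{k}\leq h_Z(t)\leq e\binom{t+k}{k}.
\]
If $Z$ lies in no $(k+1)$-plane, the lower bound can be increased by $\binom{t+k-2}{k-1}$.
\end{lemma}

\begin{proof}
The upper bound is Chardin's theorem~\cite{Ch}. A general projection maps $Z$ birationally onto a hypersurface $Z'\subset\PP^{k+1}$ of degree $e$. It gives an inclusion $A'\subset A$ of homogeneous coordinate rings, and the lower bound is $h_{Z'}(t)$.

If $Z$ lies in no $(k+1)$-plane, choose $z\in A_1\setminus A'$ and put $J=\{a\in A' : az\in A'\}$. Suppose that $J$ contains a regular sequence $a,b$ of $A'$. The relation $b(az)=a(bz)$ gives $az\in aA'$. Since $a$ is not a zero divisor in $A$, we get $z\in A'$, which is false. As $A'$ is Cohen--Macaulay, $J$ therefore has height at most one, and $A'/J$ has Krull dimension at least $k$. Multiplication by $z$ embeds $(A'/J)_{t-1}$ in $(A/A')_t$, which gives the last assertion.
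\end{proof}

\begin{lemma}\label{semicont}
If $N=2n$ and $e$ is finite, the set of $G$ near $F$ with $\deg\lambda_G\leq e$ is closed.
\end{lemma}

\begin{proof}
Let $G_m\to G$, with $\lambda_{G_m}\in H(W_m)$ and $\deg W_m\leq e$. Chow varieties are compact. After passing to a subsequence, the number of components of $W_m$ is constant, and these components converge to effective cycles $Z_i$ on $X_G$. For large $m$ their classes are the flat transports of the $[Z_i]$. Hence $\lambda_G\in H(W)$, where $W$ is the support of $\sum Z_i$.
\end{proof}

For a subvariety $Z\subset X_F$, let $H_Z$ be the kernel of $H^N(X_F)\to H^N(X_F\setminus Z)$. By \cite[III, 8.2.8]{De}, it is the image of the Gysin map from a desingularization of $Z$. Thus $H_Z$ is a Hodge substructure, and its types $(a,N-a)$ satisfy $a\leq\dim Z$. It is zero if $2\dim Z<N$. If $2\dim Z=N$, it is spanned by the classes of the components of top dimension.

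\section{Local description of Hodge loci}

\subsection{Elements of low degree in the ideals $E_j$}
The following proposition is proved in Section~\ref{prooflow}.

\begin{prop}\label{low}
Let $0<\delta\leq1/3$. There is a constant $C_\delta$, depending only on $Y$, $\OO(1)$ and $\delta$, with the following property. Let $d\geq C_\delta$, $1\leq r\leq N+2$ and $1\leq k\leq N$. Suppose that $\NL^p_\lambda$ contains to order $r$ a smooth germ of codimension $c<d^{k+1}/C_\delta$. Then there are a positive integer $\tau\leq\delta d$ and an ideal $I\subset E_{p+r}$, generated by elements of degree $\tau$, whose zero set $B\subset Y$ satisfies the following.
\begin{enumerate}
\item $B$ is cut out in $\PP^M$ by forms of degree $\tau$, and $\dim B\leq k$.
\item The union $V$ of the $k$-dimensional components of $B$ has degree at most $C_\delta\,c/d^k$.
\item If $2k>N$, no component of $V$ lies in $X_F$.
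\end{enumerate}
\end{prop}

\subsection{The asymptotic dimension count}\label{config}
Suppose $N=2n$. A {\em configuration} for $G\in\VV$ consists of an integer $\tau\geq1$ and a subset $B\subset Y$ cut out in $\PP^M$ by forms of degree $\tau$, such that $\dim B\leq n+1$ and $\dim(B\cap X_G)\leq n$. We use the following notation.
\begin{itemize}
\item $V_1,\dots,V_l$ are the components of $B$ of dimension $n+1$. Their degrees are $s_1,\dots,s_l$, and their union $V$ has degree $s$.
\item $D_{j1},D_{j2},\dots$ are the irreducible components of $V_j\cap X_G$. Their degrees are $e_{j1}\geq e_{j2}\geq\cdots$, so that $\sum_ie_{ji}\leq s_jd$.
\item $W_0$ is the union of those $n$-dimensional components of $B$ that lie in $X_G$. Its degree is $e_0$.
\end{itemize}
The {\em type} of the configuration is $(\tau,e_0,(s_j),(e_{ji}))$. To a type we attach the numbers
\[
x_j=1-\frac{e_{j1}}{s_jd},\qquad w=(n+1)\frac{e_0}{d}+\sum_js_j\,g(x_j).
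\]
The codimension of a subset of $\VV$ means that of its Zariski closure. The next proposition is proved in Section~\ref{proofcount}.

\begin{prop}\label{count}
There is a constant $C_1$, depending only on $M$, with the following property. Let $0<\delta\leq1/(M+1)$, and fix a type with $\tau\leq\delta d$ and $s\leq\delta d$. The set of $G\in\VV$ having a configuration of this type has codimension at least
\[
(1-C_1\delta)\,w\,\frac{d^{n+1}}{(n+1)!}-C_1s^2d^n .
\]
\end{prop}

\subsection{The exact dimension count}
The next proposition is proved in Section~\ref{proofexact}. In it, $W$ denotes a subvariety of pure dimension $n$.

\begin{prop}\label{exactcount}
Let $Y=\PP^{2n+1}$ and let $d$ be large in terms of $n$.
\begin{enumerate}
\item We have $\kappa_1<\kappa_2<\dots<\kappa_{\lfloor d/2\rfloor}$.
\item Let $1\leq e\leq d/2$. The set of $G$ such that $X_G$ contains some $W$ of degree $e$ has codimension at least $\kappa_e$. The inequality is strict if we exclude the $W$ that are irreducible complete intersections of type $(1,\dots,1,e)$.
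\item Consider the $W$ with $d/2<\deg W<d-(n+1)^2$ whose components all have degree at most $d/2$. The set of $G$ such that $X_G$ contains one of them has codimension greater than $\kappa_{\lfloor d/2\rfloor}$.
\end{enumerate}
\end{prop}

\section{Global description of Hodge loci}\label{global}

\subsection{A statement on monodromy}
Otwinowska uses at this point an irreducibility theorem for monodromy; see \cite{OS,DF}. We need only the invariant classes, and we determine them directly.

\begin{prop}\label{support}
Let $\lambda\in\Fil^1H^N(X_F)_\ev$. Let $I\subset S$ be generated by elements of one degree $\tau\leq d/3$, and let $B$ be its zero set. Each of the following assertions implies the next.
\begin{enumerate}
\item $I\subset E_{N+3}$.
\item $\NL^1_\lambda$ contains the germ at $F$ of the affine space $A=F+(I^2)_d$.
\item $\lambda\in\iota^*H^N(Y)+H_{B\cap X_F}$.
\end{enumerate}
\end{prop}

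\begin{proof}
Assume (1). The form $\partial F$ vanishes nowhere on $\widehat Y$, so the Koszul complex
\[
0\to\OO(t-(N+2)d)\to\dots\to(\textstyle\bigwedge^{N+1}\mathcal P)(t-d)
\xrightarrow{\partial F\wedge}K_Y(t)\to0
\]
is exact. For $t\geq(N+3)d$ its terms have no higher cohomology, since $d$ is large. Hence $K_t=\partial F\wedge\Omega^{N+1}_{t-d}$ for these $t$.

We show by induction that $I^i\subset E_{N+2+i}$ for $i\geq1$. Suppose this holds for $i$, and put $j=N+2+i$. Let $Q$ be a product of $i+1$ generators of $I$, and let $\omega\in K_t$ with
\[
t=(j+1)d-(i+1)\tau=(N+2)d+(i+1)(d-\tau)\geq(N+3)d .
\]
Write $\omega=\partial F\wedge\eta$. By \eqref{stokes}, $j\Lambda_{j+1}(Q\omega)=\Lambda_j(\partial(Q\eta))$. This is zero, because $\partial(Q\eta)\in I^iK$. The induction is complete. In particular $I^i\subset E_{i+1}$ for all $i\geq0$, and \eqref{taylor} with $p=1$ gives (2).

Assume (2). Let $\Delta=A\setminus\VV$. By analytic continuation, every transport of $\lambda$ along a path in $A\setminus\Delta$ lies in $\Fil^1$. All members of $A$ have the same $1$-jet as $F$ at the points of $B$, so their singular points lie outside $B$. Since $d-2\tau\geq3$, the system $(I^2)_d$ generates the $2$-jets at any point of $Y\setminus B$, and the $1$-jets at any two such points simultaneously. So, outside a subset of codimension two in $A$, each member of $\Delta$ has a single singular point, which is an ordinary double point. The monodromy group of $A\setminus\Delta$ is therefore generated by Picard--Lefschetz transformations.

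Consider one of them, with double point $y$, transverse parameter $u$ and vanishing cycle $v$. It sends the relevant transport $\lambda'$ of $\lambda$ to $\lambda'\pm\langle\lambda',v\rangle v$. If $\langle\lambda',v\rangle\neq0$, then $v\in\Fil^1$ for all small $u\neq0$. Choose $\omega\in K_d$ with $\omega(y)\neq0$. In Morse coordinates the hypersurface is $\sum z_i^2=u$, and the integral of $\res(\omega/G)$ over $v$ is asymptotic to a nonzero multiple of $u^{(N-1)/2}$. Thus $v\notin\Fil^1$. It follows that $\lambda$ is invariant under monodromy.

The total space $\mathcal X=\{(y,G)\in Y\times A : G(y)=0\}$ is smooth. By the global invariant cycle theorem \cite[II, 4.1.1]{De}, $\lambda$ is the restriction of a class $\widetilde\lambda$ on a smooth compactification of $\mathcal X$. The part $\mathcal X^\circ$ of $\mathcal X$ over $Y\setminus B$ is a bundle of affine spaces, so $H^N(\mathcal X^\circ)=H^N(Y\setminus B)$ as mixed Hodge structures. The restriction of $\widetilde\lambda$ to $\mathcal X^\circ$ has weight $N$. It therefore comes from a class $\alpha\in H^N(Y)$, by \cite[II, 3.2.17]{De}. Then $\lambda-\iota^*\alpha$ vanishes on $X_F\setminus B$, which is (3).
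\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{proofmain}
Let $c=\codim\NL^p_\lambda$, and let $T$ be a small representative of a component of codimension $c$. Then $T\subset\NL^1_\lambda$. Call $G\in T$ {\em general} if it is a smooth point of $T$ and avoids each of the sets of Propositions~\ref{count} and~\ref{exactcount} that has codimension greater than $c$. There are countably many such sets, so general points are dense in $T$.

Fix $\delta\leq1/(M+1)$ with $1+\delta\leq(1+\varepsilon)(1-C_1\delta)$, and take $C$ large in terms of $\delta$, $C_\delta$ and $C_1$. Let $G$ be general. Apply Proposition~\ref{low} to $\lambda_G$, with $p=1$, $r=N+2$ and $k=n+1$. It gives a set $B$ with $\dim(B\cap X_G)\leq n$, and Proposition~\ref{support} gives
\[
\lambda_G\in\iota^*H^N(Y)+H_{B\cap X_G}.
\]
Since $\lambda_G$ is a nonzero vanishing class, $H_{B\cap X_G}\neq0$. Hence $N=2n$.

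Now $(\tau,B)$ is a configuration for $G$, and $s\leq C_\delta c/d^{n+1}$. As $c\leq d^{n+2}/C$, we have $s\leq\delta d$ and
\[
C_1s^2d^n\leq C_1C_\delta^2\,c^2/d^{n+2}\leq\delta c .
\]
Since $G$ is general, the set of Proposition~\ref{count} for this type has codimension at most $c$. Therefore
\begin{equation}\label{weight}
w\,\frac{d^{n+1}}{(n+1)!}\leq(1+\varepsilon)c .
\end{equation}

The class $\lambda_G$ is a combination of the projected classes of the $D_{ji}$ and of the components of $W_0$. The cycle $V_j\cdot X_G$ is a combination of the $D_{ji}$ with positive coefficients, and its class comes from $Y$. We can therefore eliminate $D_{j1}$ for each $j$:
\[
\lambda_G\in H(W_G),\qquad\text{where }W_G=W_0\cup\bigcup_j\bigcup_{i\geq2}D_{ji}.
\]
We have $\deg W_G\leq e_0+d\sum s_jx_j$. The properties of $\Phi$ in Section~\ref{phi} give
\begin{equation}\label{degree}
\Phi\Bigl(\frac{\deg W_G}{d}\Bigr)\leq\Phi\Bigl(\frac{e_0}{d}\Bigr)+\sum_js_j\Phi(x_j)\leq w .
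\end{equation}
By \eqref{weight} and \eqref{degree}, the required bound holds for $\deg\lambda_G$. Let $G$ tend to $F$ and apply Lemma~\ref{semicont}. \qed

\subsection{Proof of Corollary~\ref{linear}}
We may assume $\varepsilon\leq1$. Suppose first that $N=2p$, and put $x=\deg\lambda/d$. Under either hypothesis, Theorem~\ref{main} applies with an arbitrarily small $\varepsilon'$ if $C$ is large. It gives
\[
x\leq\Phi(x)\leq(1+\varepsilon')(p+1)b/d .
\]
This proves (2). If $d\geq Cb$, it also shows that $x$ is small. The bound in (1) follows, since $\Phi(x)/x\to p+1$ as $x\to0$.

It remains to exclude $N\neq2p$ when $d\geq Cb$. In that case $c=\codim\NL^p_\lambda\leq d^{p+1}/C$.

If $2p<N$, Theorem~\ref{main} gives $N=2n$, so $p<n$ and $c\leq d^n/C$. It also gives $d^n/(n+1)!\leq2c$, because $\deg\lambda\geq1$. This is impossible for large $C$.

If $2p>N$, let $G$ be a smooth point of a component of codimension $c$. Apply Propositions~\ref{low} and~\ref{support} as above, but with $k=p$. Then $\lambda_G$ is the projection of a class in $H_Z$, where $\dim Z<p$. Its Hodge types $(a,N-a)$ all have $a<p$. This contradicts $0\neq\lambda_G\in\Fil^p$. \qed

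\subsection{Proof of Theorem~\ref{exact}}
Lemma~\ref{attained} below shows that $[D]_\ev$ has degree $e$ and that its Hodge locus has codimension at most $\kappa_e$. It thus suffices to assume $c=\codim\NL^p_\lambda\leq\kappa_e$, and to prove that $c=\kappa_e$ and that $\lambda$ is a multiple of some $[D]_\ev$.

We have
\[
c\leq\kappa_{\lfloor d/2\rfloor}=\bigl(g(\tfrac12)+o(1)\bigr)\frac{d^{n+1}}{(n+1)!},
\]
so Section~\ref{proofmain} applies for large $d$. Since $g$ is strictly concave on $[0,\frac12]$, we can fix $w_0$ with
\[
g(\tfrac12)<w_0<\min\bigl(1,2g(\tfrac14)\bigr).
\]
For small $\varepsilon$ and large $d$, \eqref{weight} gives $w\leq w_0$ at every general $G\in T$. By \eqref{degree}, $\deg W_G\leq w_0d<d-(n+1)^2$.

We claim that every component of $W_G$ has degree at most $d/2$. For the components of $W_0$, this follows from $(n+1)e_0\leq wd<d$. For $D_{ji}$ with $i\geq2$ and $s_j=1$, it follows from $e_{ji}\leq e_{j1}$. Suppose that $i\geq2$, $s_j\geq2$ and $e_{ji}>d/2$. Then $x_j>1/(2s_j)$, and concavity gives
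\[
w\geq s_j\,g\Bigl(\frac1{2s_j}\Bigr)\geq2g(\tfrac14).
\]
This contradiction proves the claim.

Put $e'=\deg W_G$. By Lemma~\ref{semicont}, $e'\geq e$ if $G$ is close to $F$. Since $G$ is general, Proposition~\ref{exactcount}(3) gives $e'\leq d/2$. Parts (1) and (2) of that proposition then give
\[
\kappa_e\leq\kappa_{e'}\leq c\leq\kappa_e .
\]
Hence $c=\kappa_e$ and $e'=e$, and $W_G$ is an irreducible complete intersection of type $(1,\dots,1,e)$. In particular $\lambda_G$ is a multiple of $[W_G]_\ev$. Complete intersections of this type form a compact family. Along a suitable sequence $G\to F$, the $W_G$ converge to such a scheme $D\subset X_F$, and $\lambda$ is a multiple of $[D]_\ev$. \qed

\section{Proof of Proposition~\ref{low}}\label{prooflow}

Choose linear forms $z_0,\dots,z_{N+1}$ without a common zero on $Y$. They define a finite morphism $\pi\colon Y\to\PP^{N+1}$ and a polynomial ring $R\subset S$, over which $K$ is finitely generated. Let $T$ be the given smooth germ. Let $\Theta$ be the intersection of $R_d$ with the tangent space to $T$ at $F$. It has codimension at most $c$ in $R_d$. A product of vector spaces denotes the span of the products of their elements.

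\subsection{Products of linear systems}
For a subspace $U\subset R_a$, put $\rho(U)=\dim(R_a/U)/\dim R_a$.

\begin{lemma}\label{urn}
For subspaces $U\subset R_a$ and $U'\subset R_b$, we have $\rho(UU')\leq\rho(U)+\rho(U')$.
\end{lemma}

\begin{proof}
Fix a monomial order. Then $\rho(U)$ is the proportion of monomials of degree $a$ that are not leading monomials of elements of $U$.

We use the classical description of P\'olya's urn. Choose a probability vector $(u_0,\dots,u_{N+1})$ uniformly in the simplex. Then draw $a+b$ variables independently, taking $z_i$ with probability $u_i$. By Dirichlet's integral, the product of any $t$ prescribed draws equals a given monomial $z^\alpha$ of degree $t$ with probability
\[
\frac{t!}{\alpha!}\cdot\frac{(N+1)!\,\alpha!}{(t+N+1)!}=\frac1{\dim R_t}.
\]
So, with probability at least $1-\rho(U)-\rho(U')$, the first $a$ draws give a leading monomial of $U$ and the last $b$ give a leading monomial of $U'$. In that case the whole product, which is also uniformly distributed, is a leading monomial of $UU'$.
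\end{proof}

We deduce that there is a constant $C_0$, independent of $d$ and $\Theta$, such that
\begin{equation}\label{product}
\dim\bigl(K_{jd+a}/\Theta^jK_a\bigr)\leq C_0c
\qquad(1\leq j\leq N+2,\ \ d/2\leq a\leq Nd).
\end{equation}
Indeed, fix homogeneous generators of $K$ over $R$, of degrees $k_i$, and assume $|k_i|\leq d/2$. The space in \eqref{product} is a quotient of $\bigoplus_iR_{jd+a-k_i}/\Theta^jR_{a-k_i}$. By Lemma~\ref{urn}, each summand has dimension at most
\[
jc\,\frac{\dim R_{(2N+3)d}}{\dim R_d}\leq(N+2)(2N+3)^{N+1}c .
\]

\subsection{Passing from one ideal to the next}
The following lemma is a variant of \cite[Proposition~1(2)]{O3}.

\begin{lemma}\label{step}
Let $1\leq j\leq r$, and let $P\in E_{p+j-1}$ be homogeneous of degree $a$. Then $\Lambda_{p+j}(P\,\Theta^jK_{pd-a})=0$.
\end{lemma}

\begin{proof}
Let $\theta\in\Theta$ and $\omega\in K_{pd-a}$. Choose an arc $G(u)=F+u\theta+O(u^2)$ in $T$. By hypothesis $\int_\gamma P\omega/G(u)^p=O(u^{r+1})$. Expand this integral by \eqref{taylor}. The terms with $i<j$ vanish, because $P\in E_{p+i}$. The coefficient of $u^j$ is therefore $\binom{-p}{j}\Lambda_{p+j}(P\theta^j\omega)$, and it is zero. The powers $\theta^j$ span $\Theta^j$.
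\end{proof}

\subsection{End of the proof}
Put $t=\lfloor\delta d/r\rfloor$. For $0\leq j\leq r$, let $B_j\subset\PP^{N+1}$ be the zero set of $E_{p+j}\cap R_{jt}$. Then $B_0$ is empty. We claim that
\[
h_{B_j}(t)\leq h_{B_{j-1}}(t)+C_0c\qquad(1\leq j\leq r).
\]
Let $B'$ be the union of the components of $B_j$ that do not lie in $B_{j-1}$. Choose $P\in E_{p+j-1}\cap R_{(j-1)t}$ vanishing identically on no component of $B'$. Consider the pairing
\[
R_t\times K_{(p+j)d-jt}\to\C,\qquad(Q,\omega)\mapsto\Lambda_{p+j}(PQ\omega).
\]
By Lemma~\ref{step}, its right kernel contains $\Theta^jK_{pd-jt}$. By \eqref{product}, its rank is at most $C_0c$. If $Q$ is in the left kernel, then $PQ\in E_{p+j}\cap R_{jt}$, so $Q$ vanishes on $B'$. Hence $h_{B'}(t)\leq C_0c$, which proves the claim.

Thus $h_{B_r}(t)\leq rC_0c$. If $C_\delta$ is large, this is less than $(t/2)^{k+1}/(k+1)!$, so $\dim B_r\leq k$. Let $s'$ be the degree of the $k$-dimensional part of $B_r$. Lemma~\ref{hilbert} gives
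\[
\min(s',t/2)\,\frac{(t/2)^k}{k!}\leq rC_0c .
\]
The minimum cannot be $t/2$, so $s'\leq k!\,rC_0c\,(2/t)^k$.

Put $\tau=rt$, and let $I\subset S$ be generated by $E_{p+r}\cap R_\tau$. Then $B=\pi^{-1}(B_r)$ and $\deg V\leq s'\deg Y$. This gives (2) for large $C_\delta$. It also gives (1), since we may assume $\tau\geq\deg Y$.

Suppose finally that $2k>N$ and that a component $V'$ of $V$ lies in $X_F$. By the Lefschetz hyperplane theorem, its class is $\iota^*\alpha$ for some $\alpha\in H^{2N-2k}(Y,\ZZ)$. Writing $\hyp$ for the hyperplane class, we find that $\deg V'=d\int_Y\alpha\smile\hyp^{k+1}$ is divisible by $d$. But (2) gives $\deg V<d$. This proves (3). \qed

\section{Proof of Proposition~\ref{count}}\label{proofcount}

\subsection{Preliminaries}
Call a subvariety of $\PP^M$ {\em $\tau$-isolated} if its components are irreducible components of a set cut out by forms of degree $\tau$. The first part of the next lemma is a weak form of a bound of Chardin and Philippon~\cite{CP}.

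\begin{lemma}\label{isolated}
Consider the $\tau$-isolated subvarieties $Z\subset\PP^M$ of pure dimension $k<M$ and degree $e$.
\begin{enumerate}
\item They satisfy $h_Z(t)\geq e\binom{t-M\tau+k}{k}$ for $t\geq M\tau$.
\item They form a family of dimension at most $Me\binom{\tau+k}{k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose $k=0$, and let $\mathfrak b$ be the ideal sheaf generated by the given forms. The multiplier ideal $\mathcal J(\mathfrak b^M)$ is trivial outside the zero set of $\mathfrak b$. At a point of $Z$ with maximal ideal $\mathfrak m$, it lies in $\mathcal J(\mathfrak m^M)=\mathfrak m$. So the points of $Z$ are isolated points of its zero scheme. Nadel's theorem \cite[\S9.4]{La} gives $H^1(\PP^M,\mathcal J(\mathfrak b^M)(t))=0$ for $t+M+1>M\tau$. Hence $h_Z(t)=e$ for these $t$.

If $k>0$, a general hyperplane section $Z'$ of $Z$ is $\tau$-isolated of degree $e$, and $h_Z(t)\geq h_Z(t-1)+h_{Z'}(t)$. The bound follows by induction.

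(2) Stratify the family into irreducible pieces $\mathcal B$ on which $h_Z(\tau)$ has a constant value $h$. Let $m$ be the dimension of the space of forms of degree $\tau$. For $Z\in\mathcal B$, take $M-k$ general forms of degree $\tau$ vanishing on $Z$. Then $Z$ is a union of components of their common zero set, so the forms determine $Z$ up to finitely many choices. Therefore
\[
\dim\mathcal B+(M-k)(m-h)\leq(M-k)m .
\]
Now use the upper bound $h\leq e\binom{\tau+k}{k}$.
\end{proof}

The next lemma is proved by restriction to a hyperplane, a method that Lehmann~\cite{Le} uses for similar estimates. We need a bound that is uniform in $Z$.

\begin{lemma}\label{divisors}
Let $Z\subset\PP^M$ be irreducible of dimension $k\geq1$ and degree $s$. The effective $(k-1)$-cycles of degree $e$ on $Z$ form a family of dimension less than $s\binom{\lfloor e/s\rfloor+k}{k}$.
\end{lemma}

\begin{proof}
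Let $\Gamma_e(Z)$ be the closed affine cone consisting of $0$ and the Chow forms of these cycles. Thus $\Gamma_0(Z)=\C$, and $\Gamma_e(Z)=0$ for $e<0$. We show that $\dim\Gamma_e(Z)\leq s\binom{\lfloor e/s\rfloor+k}{k}$ for $e\geq0$. For $k=1$ the dimension is $e+1$, and the bound holds.

For $k\geq2$, choose a hyperplane $L$ such that $Z'=Z\cap L$ is irreducible of degree $s$. A Chow form is a polynomial in $k$ hyperplanes. Substituting $L$ for the last of them defines a morphism $\Gamma_e(Z)\to\Gamma_e(Z')$. It sends the form of a cycle $D$ to that of $D\cdot L$, unless $Z'$ is a component of $D$, in which case it sends it to $0$. Its fibre over $0$ is thus isomorphic to $\Gamma_{e-s}(Z)$. Every component of $\Gamma_e(Z)$ passes through $0$, so
\[
\dim\Gamma_e(Z)\leq\dim\Gamma_e(Z')+\dim\Gamma_{e-s}(Z).
\]
The bound follows by induction on $k$ and $e$, using Pascal's rule.
\end{proof}

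\subsection{The count}
All implied constants below depend only on $M$.

First fix $W_0$, the $V_j$ and the $D_{ji}$, and consider the $G$ that give rise to them. Such a $G$ vanishes on $W_0$. Its divisor on the normalization of $V_j$ has prescribed support and degree, so $G|_{V_j}$ lies in a finite union of lines. Hence $G|_{V\cup W_0}$ lies in a finite union of vector spaces of dimension at most $l\leq s$. These $G$ therefore form a set of codimension at least $h_{V\cup W_0}(d)-s$.

There is a form of degree $s$ that vanishes on $V$ and on no component of $W_0$. Multiplying by it shows that
\[
h_{V\cup W_0}(d)\geq h_V(d)+h_{W_0}(d-s).
\]
Lemma~\ref{hilbert} gives $h_V(d)\geq s(d-s)^{n+1}/(n+1)!$. Since $W_0$ is $\tau$-isolated, Lemma~\ref{isolated} gives $h_{W_0}(d-s)\geq e_0(d-s-M\tau)^n/n!$. So, for fixed data, the codimension is at least
\begin{equation}\label{fixed}
s\frac{d^{n+1}}{(n+1)!}+e_0\frac{d^n}{n!}-O(\delta e_0d^n)-O(s^2d^n).
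\end{equation}

Next we count the parameters on which the data depend. By Lemma~\ref{isolated}, $W_0$ depends on $O(e_0\tau^n)=O(\delta e_0d^n)$ parameters. The variety $V$ is $s$-isolated, so it depends on $O(s^{n+2})=O(s^2d^n)$ parameters.

Put $\mu_{ji}=e_{ji}/(s_jd)$. For each $j$ we have $\sum_i\mu_{ji}\leq1$ and $\mu_{ji}\leq1-x_j$, and there are at most $s_jd$ indices $i$. By Lemma~\ref{divisors}, for a given $V_j$, the number of parameters for the $D_{ji}$ is at most
\begin{align*}
\sum_is_j\binom{\lfloor\mu_{ji}d\rfloor+n+1}{n+1}
&\leq s_j\sum_i\Bigl(\frac{(\mu_{ji}d)^{n+1}}{(n+1)!}+O\bigl(1+(\mu_{ji}d)^n\bigr)\Bigr)\\
&\leq s_j\bigl(1-g(x_j)\bigr)\frac{d^{n+1}}{(n+1)!}+O(s_j^2d^n).
\end{align*}
The last step uses the description of $1-g$ as a maximum in Section~\ref{phi}.

Subtracting all these parameters from \eqref{fixed} leaves
\[
w\frac{d^{n+1}}{(n+1)!}-O(\delta e_0d^n)-O(s^2d^n).
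\]
Since $e_0\leq wd$, the proposition follows. \qed

\section{Proof of Proposition~\ref{exactcount}}\label{proofexact}

Put $q(x)=\binom{x+n+1}{n+1}$. For $e\leq d$, a complete intersection of type $(1,\dots,1,e)$ imposes $h_e=q(d)-q(d-e)$ conditions on forms of degree $d$. These complete intersections form an irreducible family of dimension $\sigma_e$, where
\[
\sigma_1=(n+1)^2,\qquad\sigma_e=q(e)-1+n(n+2)\quad(e\geq2).
\]
Thus $\kappa_e=h_e-\sigma_e$.

We use \cite[Theorem~1.1]{Le}, due to Eisenbud and Harris for curves and to Azcue and Lehmann in general. It implies that the Chow variety of effective $n$-cycles of degree $e\geq1$ in $\PP^{2n+1}$ has dimension at most
\[
\bar\sigma(e)=\max\{e(n+1)^2,\ q(e)-1+n(n+2)\}.
\]
The function $\bar\sigma$ is convex. We have $\bar\sigma(e)=\sigma_e$ when $e$ is large in terms of $n$. If $n=1$ this holds for all $e\geq2$, because then $\sigma_e-4e=(e-2)(e-3)/2$.

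\subsection{Proof of assertion 1}
For $3\leq e\leq d/2$ we have
\[
\kappa_e-\kappa_{e-1}=\binom{d-e+1+n}{n}-\binom{e+n}{n}>0 .
\]
Also $\kappa_2-\kappa_1=\binom{d-1+n}{n}-\sigma_2+\sigma_1$, which is positive for large $d$.

\subsection{Proof of assertion 2}
If $W$ lies in an $(n+1)$-plane, it is a complete intersection of type $(1,\dots,1,e)$. These $W$ give a set of codimension at least $h_e-\sigma_e$. The reducible ones form a family of dimension less than $\sigma_e$, so for them the inequality is strict.

If $W$ lies in no $(n+1)$-plane, then $e\geq2$, and Lemma~\ref{hilbert} gives $h_W(d)\geq h_e+\binom{d+n-2}{n-1}$. These $W$ give a set of codimension at least
\[
\kappa_e+\binom{d+n-2}{n-1}-\bigl(\bar\sigma(e)-\sigma_e\bigr).
\]
For $n=1$ this is $\kappa_e+1$. For $n\geq2$ the binomial coefficient is at least $d$, while $\bar\sigma(e)-\sigma_e$ is bounded in terms of $n$. In both cases the codimension exceeds $\kappa_e$.

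\subsection{Proof of assertion 3}
Put $m=\lfloor d/2\rfloor$. Replace $W$ by a minimal union of its components having degree greater than $m$. It is then the union of two subvarieties of degrees $a,b\leq m$. Write $e=a+b=m+x$, so that $1\leq x\leq\min(a,b)$. By convexity, the number of parameters for $W$ is at most
\[
\bar\sigma(a)+\bar\sigma(b)\leq\bar\sigma(m)+\bar\sigma(x)\leq\sigma_m+q(x)-1+x(n+1)^2 .
\]
On the other hand $h_W(d)\geq h_e$ by Lemma~\ref{hilbert}, and
\[
h_e-h_m=\sum_{i=1}^x\binom{d-e+i+n}{n}\geq\sum_{i=1}^x\Bigl(\binom{i+n}{n}+d-e\Bigr)=q(x)-1+x(d-e).
\]
The codimension is therefore at least $\kappa_m+x\bigl(d-e-(n+1)^2\bigr)$, which exceeds $\kappa_m$. \qed

\section{Proof of Theorem~\ref{optimal}}\label{examples}

We keep the notation $q(x)=\binom{x+n+1}{n+1}$.

\subsection{Classes of complete intersections}
Let $Y=\PP^{2n+1}$ and $d\geq4$, so that $K_t=S_{t-2n-2}$. We first note that
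\begin{equation}\label{contain}
\text{if $\lambda\in H(W)$, every form $P$ of degree $\leq d$ vanishing on $W$ lies in $E_{n+1}(\lambda)$.}
\end{equation}
Indeed, the hypersurfaces $F+PQ$ contain $W$, so those near $F$ lie in $\NL^n_\lambda$. The linear term of \eqref{taylor} then gives $\Lambda_{n+1}(PS_{d-\deg P}K_{nd})=0$.

Let $\Pi=\{\ell_1=\dots=\ell_n=0\}$ be an $(n+1)$-plane. Let $D=\Pi\cap\{f=0\}$ be a subscheme of $X_F$, with $0<\deg f<d$. Write $F=ff'+\sum\ell_iG_i$. Then
\begin{equation}\label{ci}
E_{n+1}([D]_\ev)=(f,f',\ell_1,\dots,\ell_n,G_1,\dots,G_n).
\end{equation}
This is known \cite{Da,Vi}, and we recall the proof. Since $X_F$ is smooth, the $2n+2$ forms on the right have no common zero, so they form a regular sequence. In particular $f$ and $f'$ are coprime on $\Pi$. Exchanging $f$ with $f'$, or $\ell_i$ with $G_i$, only changes the sign of $[D]_\ev$. By \eqref{contain}, the right side of \eqref{ci} is thus contained in the left.

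The right side is a Gorenstein ideal of socle degree $(n+1)(d-2)$, which is the degree in which $\Lambda_{n+1}$ is defined. So equality holds provided $\Lambda_{n+1}\neq0$, that is, provided $[D]_\ev\neq0$. If $[D]_\ev$ were zero, we would have $[D]=(\deg f/d)\hyp^n$. This is impossible, since $\hyp^n$ is indivisible in $H^{2n}(X_F,\ZZ)$ by the Lefschetz hyperplane theorem.

\begin{lemma}\label{lower}
Suppose $F|_\Pi=f_1\cdots f_m$, where $m\geq2$ and $0<\deg f_i\leq a$. Put $D_i=\{f_i=0\}\subset\Pi$. If $H(W)$ contains all the $[D_i]_\ev$, then every form $P$ vanishing on $W$ but not on $\Pi$ has degree at least $d-a$.
\end{lemma}

\begin{proof}
Suppose $\deg P<d-a$. By \eqref{contain} and \eqref{ci}, each $f_i$ divides $P|_\Pi$. The $f_i$ are pairwise coprime, so $\deg P\geq d$, a contradiction.
\end{proof}

\begin{lemma}\label{attained}
Let $D\subset X_F$ be a complete intersection of type $(1,\dots,1,e)$ with $e\leq d/2$, and let $\lambda=[D]_\ev$. Then $\deg\lambda=e$ and $\codim\NL^n_\lambda\leq\kappa_e$.
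\end{lemma}

\begin{proof}
Clearly $\deg\lambda\leq e$. If $\lambda\in H(W)$, some form of degree $\deg W$ vanishes on $W$ but not on $\Pi$. Lemma~\ref{lower}, applied to $F|_\Pi=ff'$ with $a=d-e$, gives $\deg W\geq e$.

The pairs $(D',G)$, with $D'\subset X_G$ a complete intersection of the same type, form a smooth variety of dimension $\dim S_d-\kappa_e$. A neighbourhood of $(D,F)$ projects into $\NL^n_\lambda$. It suffices to show that $(D,F)$ is isolated in its fibre. A nearby $D'\subset X_F$ has the same class as $D$, hence the same ideal \eqref{ci}. The linear forms in this ideal cut out $D$ if $e=1$, and $\Pi$ if $e\geq2$. In both cases there are only finitely many possibilities for $D'$.
\end{proof}

\subsection{Proof of assertion 1}
By continuity of $\Phi$, we can choose $x_1,\dots,x_l\in(0,1]$ with $\sum x_j>x$ and $\sum g(x_j)<\Phi(x)+\varepsilon$. Let $F=\sum z_i^d$, and let $\zeta_1,\dots,\zeta_l$ be distinct $d$-th roots of $-1$. Put
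\[
\Pi_j=\{z_2=\zeta_jz_3,\ \ z_{2i}=\zeta_1z_{2i+1}\text{ for }2\leq i\leq n\}.
\]
Then $F|_{\Pi_j}=z_0^d+z_1^d$. Two of the $\Pi_j$ meet in an $n$-plane that does not lie in $X_F$.

Put $a_j=\lfloor(1-x_j)d\rfloor+1$, which is less than $d$ for large $d$. Write $F|_{\Pi_j}$ as a product of $\lfloor d/a_j\rfloor$ factors of degree $a_j$ and at most one nonconstant factor of smaller degree. Let $D_{ji}\subset\Pi_j$ be the divisors of these factors and $e_{ji}$ their degrees.

Multiplication of forms is a finite map on projective spaces. Hence the $G$ whose restriction to $\Pi_j$ is a product of nearby factors form a germ of codimension
\[
q(d)-1-\sum_i\bigl(q(e_{ji})-1\bigr)
\leq q(d)-\sum_i\frac{e_{ji}^{n+1}}{(n+1)!}
=\bigl(g(x_j)+o(1)\bigr)\frac{d^{n+1}}{(n+1)!}.
\]
The codimension of the intersection of these $l$ germs is at most the sum of their codimensions. So every $\lambda$ in the span $U$ of the $[D_{ji}]_\ev$ satisfies the required bound on $\codim\NL^n_\lambda$. It also satisfies $\deg\lambda\leq ld$.

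There are only finitely many spaces $H(W)$ with $\deg W\leq ld$. Choose a rational $\lambda\in U$ outside all those that do not contain $U$. Let $W$ realize $\deg\lambda$. Then $U\subset H(W)$.

Fix $j$. Let $W_j$ be the union of the components of $W$ lying in $\Pi_j$, and let $W'$ be the union of the others. We claim that some form of degree $O(\sqrt d)$ vanishes on $W'$ but not on $\Pi_j$. Take a general linear projection to $\PP^{n+2}$ (the identity if $n=1$). It maps $\Pi_j$ onto a hyperplane that contains the image of no component of $W'$. For some $t=O(\sqrt d)$ we have $\binom{t+n+2}{n+2}>ld\binom{t+n}{n}$. By Lemma~\ref{hilbert}, a nonzero form of degree $t$ then vanishes on the image of $W'$. Dividing it by the highest possible power of the equation of the hyperplane proves the claim.

Multiply this form by one that cuts out $W_j$ on $\Pi_j$. Lemma~\ref{lower} gives
\[
\deg W_j\geq d-a_j-O(\sqrt d)=x_jd-O(\sqrt d).
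\]
No component of $W$ lies in two of the $\Pi_j$. Hence $\deg\lambda\geq\sum\deg W_j\geq xd$ for large $d$. \qed

\subsection{Proof of assertion 2}
We use the classical construction by cones. Put $u=N-n-1$ and $m=N-2u\in\{1,2\}$. If $u=0$, then $N=2$, and any nonzero class of type $(2,0)$ will do.

Suppose $u\geq1$. Let $X'\subset X_F$ be the Fermat variety of dimension $m$ in the first $m+2$ coordinates. The Fermat variety in the last $2u$ coordinates contains two disjoint $(u-1)$-planes. Let $Z_1,Z_2\subset X_F$ be the cones over $X'$ with these vertices. Each is resolved by a $\PP^u$-bundle over $X'$. Pull-back followed by the Gysin map defines morphisms $\varphi_1,\varphi_2\colon H^m(X')\to H^N(X_F)$ of bidegree $(u,u)$.

The two cones meet transversally in $X_F$, exactly along $X'$. Hence $\langle\varphi_1\alpha,\varphi_2\beta\rangle=\pm\langle\alpha,\beta\rangle$, and $\varphi_1$ is injective. Since $d\geq4$, there is a nonzero $\alpha\in H^{m,0}(X')$. Then $\lambda=\varphi_1\alpha$ is a nonzero class of type $(n+1,u)$, and it is a vanishing class because $u\neq n+1$. It keeps its type on all nearby hypersurfaces containing $Z_1$. As $Z_1$ lies in an $(n+2)$-plane, this imposes at most $\binom{d+n+2}{n+2}$ conditions. \qed

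\section{Proof of Theorem~\ref{jets}}\label{proofjets}

We extend the first few forms $\Lambda_j$ to the periods of a new class, to which Proposition~\ref{support} applies. Here $Y=\PP^{2n+1}$, and $\Omega^\bullet$ is the algebra of polynomial differential forms on $\C^{N+2}$.

Put $k=n+r-2$. If $k>N$, then $n=1$ and $r=4$, and the result is the Lefschetz $(1,1)$ theorem. Otherwise apply Proposition~\ref{low} with $p=n$ and $\delta=1/(4N+8)$. It gives an ideal $I\subset E_{k+2}$. Take general elements $f_1,\dots,f_{N+1-k}$ of $I_\tau$. They form a regular sequence. Their zero set $Z$ in $X_F$ has dimension at most $k-1$ outside $B$, so by Proposition~\ref{low}
\[
\dim Z\leq\max(n,k-1).
\]
For $j\geq k+2$, let $I_j$ be the ideal generated by the $f_i^{\,j-k-1}$.

\subsection{Extension of the periods}

\begin{lemma}\label{koszul}
For $j\geq k+2$, the following sequence, whose maps are $\partial F\wedge$, is exact:
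\[
(\Omega^N/I_{j+1}\Omega^N)_{(j-1)d}\to(\Omega^{N+1}/I_{j+1}\Omega^{N+1})_{jd}\to(K/I_{j+1}K)_{(j+1)d}\to0 .
\]
\end{lemma}

\begin{proof}
This is the end of the Koszul complex of the partial derivatives of $F$ on $S/I_{j+1}$, in degree $(j+1)d-N-2$. The ring $S/I_{j+1}$ is Cohen--Macaulay of dimension $k+1$. So $k+1$ general combinations of the derivatives form a regular sequence on it. Let $\bar S$ be the quotient. It is an Artinian complete intersection, and it vanishes in degrees greater than $(k+1)d+(N+1)(j-k)\tau$.

Our Koszul homology equals that of the remaining derivatives on $\bar S$. Hence $H_0$ and $H_1$ vanish in degrees greater than $(k+2)d+(j-k)d/4$. Since $j-k\geq2$, the degree $(j+1)d-N-2$ exceeds this bound once $d>2N+4$.
\end{proof}

Put $\Lambda'_j=\Lambda_j$ for $j\leq k+2$. We construct inductively linear forms $\Lambda'_j$ on $K_{jd}$ that satisfy \eqref{stokes} and vanish on $I_jK$ for $j\geq k+2$. Given $\Lambda'_j$ with $j\geq k+2$, put
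\[
\Lambda'_{j+1}(\partial F\wedge\eta+\omega)=\tfrac1j\Lambda'_j(\partial\eta)
\qquad\text{for }\omega\in I_{j+1}K .
\]
By Lemma~\ref{koszul}, every element of $K_{(j+1)d}$ has this form. To check that $\Lambda'_{j+1}$ is well defined, suppose $\partial F\wedge\eta\in I_{j+1}K$. The lemma gives $\eta=\partial F\wedge\xi+\eta'$ with $\eta'\in I_{j+1}\Omega^{N+1}$. Then $\partial\eta'\in I_jK$, and so
\[
\Lambda'_j(\partial\eta)=-\Lambda'_j(\partial F\wedge\partial\xi)
=-\tfrac1{j-1}\Lambda'_{j-1}(\partial\partial\xi)=0 .
\]

\subsection{End of the proof}
Apply \eqref{stokes} to the contraction of $\omega\in K_{jd}$ with the Euler field. It gives $\Lambda'_{j+1}(F\omega)=\Lambda'_j(\omega)$. Hence $\omega/F^j\mapsto\Lambda'_j(\omega)$ is a well defined linear form on the algebraic forms of top degree and weight zero on $\C^{N+2}\setminus\{F=0\}$. By \eqref{stokes} it vanishes on exact forms. By the algebraic de Rham theorem, it is a linear form on
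\[
H^{N+2}(\C^{N+2}\setminus\{F=0\})\simeq H^{N+1}(\PP^{N+1}\setminus X_F)\simeq H^N(X_F)_\ev .
\]
So the $\Lambda'_j$ are the period forms of a class $\lambda'\in H^N(X_F)_\ev$.

Since $\Lambda'_{n+1}=\Lambda_{n+1}$, we have $\lambda'-\lambda\in\Fil^{n+1}$. Thus $\lambda'\in\Fil^n$, and $\lambda$ is its component of type $(n,n)$. The ideal $I_{N+3}\subset E_{N+3}(\lambda')$ is generated in degree $(N+2-k)\tau\leq d/3$. By Proposition~\ref{support}, $\lambda'$ lies in $\C\hyp^n+H_Z$. This space is a Hodge substructure, so it also contains $\lambda$.

If $r\leq3$, then $\dim Z\leq n$, and $\deg\lambda<\infty$. If $r=4$, then $\dim Z\leq n+1$. By semisimplicity of polarized Hodge structures, the rational class $\lambda$ is, modulo $\hyp^n$, the Gysin image of a rational Hodge class on a desingularization of $Z$. On each component that class has degree $0$ or $2$. It is algebraic by the Lefschetz $(1,1)$ theorem. \qed

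\subsection{The first order does not suffice}\label{fake}
The following example is a variant of the fake linear cycles of~\cite{DV}. Let $I=(z_0,\dots,z_n)$, with zero set $L$, and let $F$ be very general in $A=\sum z_i^d+(I^2)_d$.

The Jacobian ideal of $F$ lies in $J=I+(z_{n+1}^{d-1},\dots,z_{2n+1}^{d-1})$, which is Gorenstein of socle degree $(n+1)(d-2)$. By Griffiths' description of $H^{n,n}(X_F)_\ev$ through the Jacobian ring, there is a nonzero class $\lambda$ of type $(n,n)$ with $E_{n+1}(\lambda)=J$. The Zariski tangent space to $\NL^n_\lambda$ is $J_d$, which has codimension $\kappa_1$.

Since $F$ is very general, every $n$-cycle $D$ on $X_F$ deforms with $F$ along $A$. So $[D]_\ev$ satisfies assertion~2 of Proposition~\ref{support}, with $B=L$. As $\dim(L\cap X_F)=n-1$, we get $[D]_\ev=0$. Hence $\deg\lambda=\infty$.

\end{document}
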